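\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\ball}{\mathrm B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ob}{\mathfrak o}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
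\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{On the existence of self-sustained time-periodic Navier--Stokes flow past a rigid body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The three-dimensional Navier--Stokes flow past a rigid body is considered, with no-slip boundary condition, constant velocity at infinity and no external force. It is shown that for some smooth body, diffeomorphic to a ball, a branch of steady flows undergoes a Hopf bifurcation as the Reynolds number passes a critical value. In particular, these time-independent data admit non-stationary time-periodic flows. No spectral assumption is made. The oscillation is produced by the far field of the Oseen fundamental solution, which couples two distant parts of the body with opposite signs.
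\end{abstract}

\section{Introduction}

We ask whether the Navier--Stokes equations
\begin{equation}\label{NS}
\left\{\begin{aligned}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p&=0&&\text{in }\TT\times\Omega,\\
\Div u&=0&&\text{in }\TT\times\Omega,\\
u&=0&&\text{on }\TT\times\partial\Omega,\\
\lim_{|x|\to\infty}u(t,x)&=\lambda e_1&&\text{for }t\in\TT
\end{aligned}\right.
\end{equation}
can have a solution that really depends on time. Here $\Omega=\R^3\setminus K$ is the region outside a rigid body $K$ at rest, $u$ and $p$ are velocity and pressure, and $\lambda>0$ is the Reynolds number. The period $\mathcal T$ of the time axis $\TT=\R/\mathcal T\Z$ is one of the unknowns. Since there is no force and the data are constant, an oscillation has to be sustained by the flow itself.

Such oscillations are familiar from experiments on wakes, and their onset is attributed to a Hopf bifurcation. Bifurcation theorems for bounded domains go back to \textsc{Iudovich} \cite{Iudovich}, \textsc{Iooss} \cite{Iooss}, and \textsc{Joseph} and \textsc{Sattinger} \cite{JS}. For the flow past a body they are due to \textsc{Babenko} \cite{Babenko}, \textsc{Sazonov} \cite{Sazonov} and \textsc{Galdi} \cite{GaldiHopf3,GaldiHopf2}. These theorems are conditional: they assume that a simple, non-resonant pair of eigenvalues of the linearization crosses the imaginary axis. Time-periodic flows with steady data have been found in bounded or periodic domains with a body force; see \textsc{Arioli} and \textsc{Koch} \cite{AK}, \textsc{van den Berg}, \textsc{Breden}, \textsc{Lessard} and \textsc{van Veen} \cite{BBLV}, and \textsc{Chen} \cite{Chen}. For \eqref{NS}, to our knowledge, the spectral assumptions have not been verified for any body, and no non-stationary solution was known.

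Theorem \ref{thm:main} below provides a smooth body, diffeomorphic to a ball, for which these assumptions hold and a branch of time-periodic solutions to \eqref{NS} bifurcates from a branch of steady ones. The body is not explicit, and we do not treat the flow past a sphere or the stability of the periodic flows.

Our argument shares some features with the approach of \textsc{Eiter} \cite{Eiter}, which builds on work of \textsc{Galdi} and \textsc{Kyed} \cite{GK}. There a flow is split into its time mean and a purely periodic part. Each part is written as a convolution with its own Oseen fundamental solution, and the far field is that fundamental solution applied to the net force. We use the resulting decay estimates. A similar far-field expansion, applied to a neutral mode of a steady flow and to its adjoint, shows that two distant copies of the mode can act on each other with opposite signs. This forces a pair of eigenvalues through the imaginary axis away from the origin. The same splitting then yields the periodic solutions, as in \cite{GaldiHopf3,GaldiHopf2}.

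Some further ingredients have their origin elsewhere. That non-reciprocal coupling favors oscillations is well known in physics; see \textsc{Fruchart} et al.\ \cite{FHLV}. We first work with porous obstacles and replace them by rigid ones through Brinkman's law, as justified by \textsc{Allaire} \cite{Allaire} and by \textsc{Hillairet}, \textsc{Moussa} and \textsc{Sueur} \cite{HMS}. The function space for steady flows is that of \textsc{Galdi} \cite{Galdi07}, absolutely convergent Fourier series were used by \textsc{Eiter} and \textsc{Kyed} \cite{EK}, and our genericity arguments are in the spirit of \textsc{Uhlenbeck} \cite{Uhlenbeck}.

Section \ref{sec:not} fixes the notation, and Section \ref{sec:fund} contains the results on fundamental solutions. In Section \ref{sec:deg} we find a porous obstacle with a neutral mode, and in Section \ref{sec:imag} we couple two copies of it. The main theorem is stated and proved in Section \ref{sec:main}.

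\section{Notation}\label{sec:not}

We write $x=(x_1,x')$, $r=|x'|$ and $s(x)=|x|-x_1$. The open ball of radius $R$ about $x$ is $\ball_R(x)$, and $\ball_R=\ball_R(0)$, $\ball^R=\{|x|>R\}$. We set $a\odot b=\frac12(a\otimes b+b\otimes a)$. The time mean of a function on $\TT\times\R^3$ is $\cP f$, and $\cP_\perp f=f-\cP f$. The letters $C,c$ stand for positive constants that may change from line to line.

Let $V$ be the closure of the solenoidal test fields $C^\infty_{0,\sigma}(\R^3)$ in the norm $\norm{\nabla\cdot}_2$, and let $V'$ be its dual. Pairings $\dual\cdot\cdot$ and dot products are bilinear, also for complex fields, and $A^T$ is the transpose of an operator $A$. Equations for solenoidal fields are understood modulo gradients. We put
\[
\cB(v,w)=\Div(v\otimes w+w\otimes v),\qquad\text{so that}\qquad
\norm{\cB(v,w)}_{V'}\le2\norm{\,|v||w|\,}_2 .
\]

We use the Lyapunov--Schmidt reduction in the following form. Let $A_0$ be a Fredholm operator of index $0$, and let $\phi_j$ and $\phi_j^*$, $1\le j\le m$, be bases of $\ker A_0$ and $\ker A_0^T$. Choose $h_j,h_j^*\in C_0^\infty$ with $\dual{h_i}{\phi_j^*}=\dual{h_i^*}{\phi_j}=\delta_{ij}$. For $A$ near $A_0$ the system
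\begin{equation}\label{border}
A\psi=f+\textstyle\sum_jc_jh_j,\qquad\dual{h_j^*}\psi=d_j
\end{equation}
has a unique solution $(\psi,c)$. For $f=0$ we write $c=E(A)d$ and call $E$ the \emph{reduced function}. It is analytic, and $\dim\ker E(A)=\dim\ker A$. If $\cG f$ denotes the solution $\psi$ for $A=A_0$ and $d=0$, then
\begin{equation}\label{Eexp}
E(A_0+N)_{ij}=\dual{N\phi_j}{\phi_i^*}-\dual{N\cG N\phi_j}{\phi_i^*}+O(\norm N^3).
\end{equation}

\section{Fundamental solutions and porous media}\label{sec:fund}

For $\lambda\in[\frac12,2]$ and $\omega\in\R$ let $\cR_\omega=(i\omega+\lambda\partial_1-\Delta)^{-1}$ be the Fourier multiplier with symbol
\[
\frac1{|\xi|^2+i(\omega+\lambda\xi_1)}\Big(I-\frac{\xi\otimes\xi}{|\xi|^2}\Big).
\]
The kernels of $\cR_{k\omega}$, $k\neq0$, are the Fourier coefficients of the purely periodic fundamental solution of \cite{GK,Eiter}. For $\lambda=1$ the kernel of $\cR_0$ is the steady Oseen tensor
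\begin{equation}\label{Gamma}
\Gamma(x)=\frac1{4\pi}(I\Delta-\nabla^2)\int_0^{s(x)/2}\frac{1-e^{-\tau}}\tau\dd\tau .
\end{equation}
For $j=0,1$ one has $|\nabla^j\Gamma|\le C|x|^{-1-j}$ in $\ball_1$ and $|\nabla^j\Gamma|\le C[|x|(1+s(x))]^{-1-j/2}$ in $\ball^1$; see \cite[Section VII.3]{GaldiBook} and \cite[Section 3]{Eiter}. Hence $\Gamma\in L^q$ for $2<q<3$, $\nabla\Gamma\in L^q$ for $\frac43<q<\frac32$, and
\begin{equation}\label{Gammaest}
(1+|x|)^{\frac1{20}}\Gamma\in L^{5/2},\qquad(1+|x|)^{\frac1{20}}\nabla\Gamma\in L^{7/5},\qquad|\Gamma|\le C\min\{r^{-1},r^{-2}\}.
\end{equation}

By Plancherel's theorem, $\re\dual f{\overline{\cR_\omega f}}=\norm{\nabla\cR_\omega f}_2^2$, and $\cR_\omega$ is an isomorphism from $V'$ onto
\[
X_\omega=\{w\in V\mid(i\omega+\lambda\partial_1)w\in V'\}.
\]
For $\omega\ne0$ we have $X_\omega=V\cap V'\subset L^2$, which expresses the faster decay of purely periodic fields.

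\begin{lem}\label{lem:R}
We have $\norm w_4^4\le C\norm{(i\omega+\lambda\partial_1)w}_{V'}\norm{\nabla w}_2^3$ and
$\norm{\cR_\omega f}_4\le C(1+|\omega|)^{-1/8}\norm f_{V'}$. If $(\lambda_n,\omega_n)\to(\lambda,\omega)$ and $f_n\rightharpoonup f$ in $H^{-1}(\R^3)$ with supports in a fixed ball, then $\cR_{\omega_n}f_n\to\cR_\omega f$ in $L^4$.
\end{lem}

\begin{proof}
The embeddings $\dot H^{1/4}(\R)\subset L^4(\R)$ and $\dot H^{1/2}(\R^2)\subset L^4(\R^2)$, applied to $e^{i\omega x_1/\lambda}w$, give $\norm w_4^2\le C\int|\omega+\lambda\xi_1|^{1/2}|\xi'||\hat w|^2\dd\xi$. H\"older's inequality yields the first estimate, and the second one for $|\omega|\le1$. For $|\omega|\ge1$ and $w=\cR_\omega f$ we use $|\omega|\norm w_2^2\le\lambda\norm{\nabla w}_2\norm w_2+\norm f_{V'}^2$ and interpolate between $L^2$ and $L^6$.

For the last claim, note that $\hat f_n\to\hat f$ locally uniformly. So the parts of $f_n$ with $|\xi|\le\Lambda$ converge in $V'$, while the other parts contribute $O(\Lambda^{-1/4})$ in $L^4$. For fixed $f$, continuity in $(\lambda,\omega)$ is clear if $\hat f$ has compact support in $\R^3\setminus\{0\}$, and follows in general by density.
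\end{proof}

We recall two results on the nonlinear problem.

\begin{thm}\label{thm:known}
Let $v\in L^2(\TT;V)$ solve $\partial_tv-\Delta v+\lambda\partial_1v+v\cdot\nabla v=f$ in the weak sense.
\begin{enumerate}[(a)]
\item If $f\in C_0^\infty(\TT\times\R^3)$ and $\cP_\perp v\in L^\infty(\TT;L^2)\cap L^6(\TT\times\R^3)$, then
\begin{equation}\label{decay}
|\cP v(x)|\le C\big[(1+|x|)(1+s(x))\big]^{-1},\qquad|\cP_\perp v(t,x)|\le C(1+|x|)^{-3}.
\end{equation}
\item If $v$ is steady and $f\in L^1\cap L^\infty$, then $v\in L^q$ for $q>2$ and $\nabla v\in L^q$ for $q>\frac43$.
\end{enumerate}
\end{thm}

\begin{proof}
See \cite[Theorem 4.5]{Eiter} and \cite[Theorem X.6.4]{GaldiBook}.
\end{proof}

We now introduce the porous obstacles. Let $D$ be symmetric and positive definite. The Stokes resistance matrix of the ellipsoid $D\overline\ball_1$ is given by Oberbeck's formula \cite[Section 5-11]{HB},
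\[
16\pi\Big(\int_0^\infty\frac{I+D^2(D^2+\tau)^{-1}}{\det(D^2+\tau)^{1/2}}\dd\tau\Big)^{-1}.
\]
This map is homogeneous of degree one. At $D=I$ it has the value $6\pi I$ and the invertible derivative $D'\mapsto\frac{6\pi}5(2(\operatorname{tr}D')I-D')$. So we can fix an open convex cone $\cC\ni I$ of positive definite matrices and a continuous map $A\mapsto D(A)$ on $\cC$ such that $D(A)\overline\ball_1$ has resistance matrix $A$.

\begin{defn}
A \emph{medium} is a smooth map $M\colon\R^3\to\cC$ that is real analytic outside a compact set and satisfies $|M(x)|\le Ce^{-c|x|}$. A \emph{steady state} is a pair $(M,v)$ of a medium and a real field $v\in X_0$ such that $u=\lambda e_1+v$ solves
\begin{equation}\label{Brink}
-\Delta u+u\cdot\nabla u+Mu=0 .
\end{equation}
It is \emph{degenerate} if $L=-\Delta+\lambda\partial_1+\cB(v,\cdot)+M\colon X_0\to V'$ is not invertible.
\end{defn}

Until Proposition \ref{prop:Re} we take $\lambda=1$. By local regularity, $v$ is smooth, and $\norm v_{W^{1,\infty}}$ is bounded in terms of $\norm{\nabla v}_2$ and $\norm M_\infty$. In particular, solutions that converge in $X_0$ converge uniformly. Testing \eqref{Brink} with $v$ gives
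\begin{equation}\label{energy}
\norm{\nabla v}_2^2+\int Mu\cdot u=\int Mu\cdot e_1 .
\end{equation}
Approximating $v$ and $M$ by compactly supported fields, we see from Lemma \ref{lem:R} that
\begin{equation}\label{T}
T_\omega=\cR_\omega\big(\cB(v,\cdot)+M\big)
\end{equation}
is compact on $L^4$, is norm continuous in $\omega\in\R$, and tends to $0$ as $|\omega|\to\infty$. So $i\omega+L\colon X_\omega\to V'$ is Fredholm of index $0$, with the same kernel as $I+T_\omega$. The transpose is $L^T\psi=-\Delta\psi-u\cdot\nabla\psi+\psi_j\nabla u_j+M\psi$, $\psi\in V$.

The next lemma contains the far-field effect on which the construction rests.

\begin{lem}\label{lem:far}
Let $(M,v)$ be a steady state, let $\phi\in\ker L$ and $\phi^*\in\ker L^T$ be real, and set
\[
g=-\cB(v,\phi)-M\phi,\qquad g^*=\big(\nabla\phi^*+(\nabla\phi^*)^T\big)v-M\phi^* .
\]
Then $\phi,\phi^*\in L^q$ for $q>2$, $\nabla\phi,\nabla\phi^*\in L^q$ for $\frac43<q\le2$, and $g,g^*\in L^1$. The vectors $b=\int g$ and $b^*=\int g^*$ satisfy
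\begin{equation}\label{b}
b_1=-\dual{Me_1}\phi,\qquad b_1^*=-\dual{\partial_1v+Me_1}{\phi^*}.
\end{equation}
If $b_1b_1^*\ne0$, there is a ball $U$ such that $J(z)=\int g^*(x-z)\cdot\phi(x)\dd x$ satisfies
\begin{equation}\label{J}
c\le d^2J(z)\le C,\qquad c\le-d^2J(-z)\le C
\end{equation}
for all $z\in dU$ outside a set of measure $o(d^3)$, as $d\to\infty$.
\end{lem}

\begin{proof}
We have $\phi=\Gamma*g$ and $\phi^*=\Gamma(-\,\cdot)*g^*$. Both $\psi=\phi$ and $\psi=v$ satisfy
\begin{equation}\label{conv}
|\psi|\le C|\Gamma|*e^{-c|\cdot|}+C|\nabla\Gamma|*(|v||\psi|).
\end{equation}
Since $\phi\in L^4\cap L^\infty$, Theorem \ref{thm:known}(b) and Young's inequality give $\phi\in L^q$ for $q>2$. Hence $g,g^*\in L^q$ for $1<q\le2$. Young's inequality now gives the other integrability claims, and then $g,g^*\in L^1$. Integration by parts yields \eqref{b}.

Multiply \eqref{conv} by $w_m=\min\{1+|x|,m\}^{1/20}$. By \eqref{Gammaest},
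\[
\norm{w_m\psi}_3\le C(R)+C\norm v_{L^{7/2}(\ball^R)}\norm{w_m\psi}_3
\]
uniformly in $m$. For large $R$ we absorb the last term, so that $(1+|x|)^{1/20}\psi\in L^3$. As all gradients lie in $L^{3/2}$, we obtain $\int_{\ball^R}(|g|+|g^*|)\le CR^{-1/20}$.

Now $J(z)=\iint g^*(x)\cdot\Gamma(z+x-y)g(y)\dd x\dd y$. By \eqref{Gammaest}, the integral of $|\Gamma|$ over any ball of radius $Cd$ is $O(d\log d)$. So the region $|x|+|y|>\sqrt d$ contributes $O(d^{-1/40}\log d)$ to $d^2J(d\,\cdot)$ in $L^1_{\rm loc}$. Since $\log s$ is harmonic off the axis, \eqref{Gamma} gives
\[
d^2J(dz)\to j(z)\coloneqq-\tfrac1{4\pi}\,b^*\cdot\nabla^2\log s(z)\,b\qquad\text{in }L^1_{\rm loc}(\{z'\ne0\}).
\]
A quarter turn about the $x_1$-axis reverses the sign of $b_2b_2^*-b_3b_3^*$, so we may choose coordinates in which this number vanishes. Using $\partial_1\log s=-1/|z|$, we find on the plane $z_3=0$ that
\[
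-4\pi|z|^3j(z)=(b_1b_1^*-b_2b_2^*)z_1+(b_1b_2^*+b_2b_1^*)z_2 .
\]
The coefficients are the real and imaginary part of $(b_1+ib_2)(b_1^*+ib_2^*)\ne0$. Hence $j(z)>0>j(-z)$ on some closed ball away from the axis, and \eqref{J} follows.
\end{proof}

For a steady state let $\cN$ be the space of real symmetric matrix fields $N\in C_0^\infty(\{u\ne0\})$ with $Nu=0$. Replacing $M$ by $M+N$ keeps $v$ and changes $L$ into $L+N$. Small elements of $\cN$ will always be taken from a finite-dimensional subspace, so that $M+N$ is again a medium.

\begin{lem}\label{lem:UC}
Let $\Psi,\Psi^*\ne0$ solve $(i\omega+L)\Psi=0$ and $(i\omega+L^T)\Psi^*=0$. Assume that they belong to $V$ if $\omega\neq0$, and to $V+\CC e_1$ if $\omega=0$. Then they do not vanish on any open set, and there are a point $x$ with $u(x)\ne0$ and a real vector $n\perp u(x)$ such that $(n\cdot\Psi(x))(n\cdot\Psi^*(x))\ne0$. In particular, $\dual{N\Psi}{\Psi^*}\ne0$ for some $N\in\cN$.
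\end{lem}

\begin{proof}
Each of $u,\Psi,\Psi^*$ solves, together with its curl, an elliptic system with principal part $\Delta$. This gives unique continuation \cite{Aronszajn} and analyticity in some $\ball^R$ \cite{Morrey}, where we may assume $|v|\le\frac12$. It thus suffices to show that neither $\Psi\times u$ nor $\Psi^*\times u$ vanishes identically in $\ball^R$.

Suppose that one of the two fields equals $\beta u$ there. Then $u\cdot\nabla\beta=0$, and $\beta$ has a limit at infinity. All streamlines in $\{x_1>R\}$ run to infinity, so $\beta$ is constant, and $\beta\ne0$ by unique continuation. Thus $\omega=0$, and $Lu=0$ or $L^Tu=0$ in $\ball^R$. In both cases \eqref{Brink} shows that $-\Delta u+Mu$ is a gradient there. Hence $\Delta\curl v-\curl(Mu)$ has compact support, and $F(\xi)=|\xi|^2\xi\times\hat v(\xi)$ is smooth. On the other hand,
\[
F(\xi)=\frac{|\xi|^2}{|\xi|^2+i\xi_1}\,\xi\times\hat f(\xi),\qquad f=-v\cdot\nabla v-Mu\in L^1 .
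\]
Rays with $\xi_1\ne0$ give $\nabla F(0)=0$. Rays with $\xi_1=0$ then give $\hat f(0)=0$, that is, $\int Mu=0$. This contradicts \eqref{energy}.
\end{proof}

Finally, we describe the local response to a point force. Let
\[
S(x)=\frac1{8\pi}\Big(\frac I{|x|}+\frac{x\otimes x}{|x|^3}\Big),\qquad
S_1(x)=-\frac1{32\pi}\Big(3|x|I-\frac{x\otimes x}{|x|}\Big).
\]
Here $S$ is the Stokes fundamental solution, $\Div S_1=0$ and $-\Delta S_1=S$. For orthogonal unit vectors $k,m$ and $x=\tau m$ one has
\begin{equation}\label{line}
Sk=\frac k{8\pi|\tau|},\qquad-(a\cdot\nabla)S_1k=\frac{\sgn\tau}{32\pi}\big(3(a\cdot m)k-(a\cdot k)m\big).
\end{equation}

\begin{lem}\label{lem:point}
Let $a$ and $A$ be smooth real vector and matrix fields, and let $k\in\R^3$. Let $w$ be a solenoidal distribution such that $i\omega w-\Delta w+a\cdot\nabla w+Aw-k\delta_0$ is smooth near $0$, modulo gradients. Then, near $0$,
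\[
w-Sk+(a(0)\cdot\nabla)S_1k\in W^{2,2}\subset C^0,\qquad\im w+\omega S_1k\in C^1 .
\]
\end{lem}

\begin{proof}
The first field solves the same system with a right-hand side of size $O(|x|^{-1})$. Consequently $\re w-Sk$ is bounded, and the second field solves the system for $\omega=0$ with a bounded right-hand side. Both claims follow from local $L^q$ regularity.
\end{proof}

By subtracting a local parametrix, one sees that solution operators such as $L^{-1}$, $\cG$ and their transposes extend continuously to compactly supported distributions and do not enlarge singular supports. We use this when we let a perturbation concentrate at a point.

\section{A degenerate steady state}\label{sec:deg}

This section is devoted to the following result.

\begin{prop}\label{prop:deg}
There exists a degenerate steady state.
\end{prop}

We place a weak annular vane behind a weak annular screen. The lift of the vane depends on the position of the wake of the screen, and it displaces this wake in turn. The gain of this loop grows like the logarithm of the distance, which will be incompatible with unique solvability.

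We admit a viscosity $\nu$ in front of $\Delta u$ in \eqref{Brink}; the scaling $u(\nu x)$, $\nu M(\nu x)$ removes it again. Fix a function $0\le a\in C_0^\infty(\R^2)$, $a\ne0$, supported in the open unit disc. Fix $\gamma>0$ with $I+2\gamma e_1\odot e\in\cC$ for all unit vectors $e$. For small $\eps>0$ let
\[
\ell=\exp(\eps^{-3}),\qquad|\mu|\le\ell,\qquad R\ge4\ell,\qquad\nu=1/R .
\]
In the meridional coordinates $y=(x_1,r-R)$ we put $P_1=(-\ell,0)$, $P_2=(0,\mu)$ and
\[
M_\mu=\eps a(y-P_1)I+\eps a(y-P_2)(I+2\gamma e_1\odot e_r).
\]
Constants in this section do not depend on $\eps,\mu,R$. We call a field \emph{symmetric} if it is axisymmetric without swirl. For such a field $v$ we write $\curl v=\varpi e_\vartheta$ and $\zeta=\varpi/r$. We use the classical transport equations for $\zeta$ and for the Bernoulli function $H=p+\frac12(|u|^2-1)$, where $p$ vanishes at infinity. Let $[\Theta]=\sup_t\int_{x_1=t}|\Theta|\dd x'$.

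\begin{lem}\label{lem:apriori}
There are $\delta\in(0,\frac14]$ and $C_0$ such that the following holds for small $\eps$ and $\theta\in[0,1]$. If $v\in X_0$ is a symmetric solution for $M=\theta M_\mu$ with $\norm v_\infty\le\delta$, then $\norm v_\infty\le C_0\eps$.
\end{lem}

\begin{proof}
The force $f=-Mu$ is $O(\eps)$ and is supported in two tori of volume $O(R)$. We have
\begin{align*}
u\cdot\nabla H-\nu\Delta H&=\sigma\coloneqq f\cdot u-\nu\Div f-\nu\varpi^2,\\
u\cdot\nabla\zeta-\nu\big(\Delta+\tfrac2r\partial_r\big)\zeta&=g\coloneqq r^{-1}e_\vartheta\cdot\curl f .
\end{align*}
The energy equality gives $\nu\norm{\nabla v}_2^2\le C\eps R$, and hence $\norm\sigma_1\le C\eps R$.

\emph{Step 1: cross sections.} Let $\eta=\min\{1,e^{-(x_1-t)/(2\nu)}\}$. Since $u_1\ge\frac12$, we have $-u\cdot\nabla\eta-\nu\Delta\eta\ge\frac12\delta_{\{x_1=t\}}$. We test the differential inequalities for $|H|$ and $\zeta^4$ with $\eta$. The term $\frac2r\partial_r$ gives a contribution of favorable sign on the axis, and we obtain
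\begin{equation}\label{cross}
\int_{x_1=t}|H|\dd x'\le2\int\eta|\sigma|,\qquad\int_{x_1=t}\zeta^4\dd x'\le8\int\eta|\zeta|^3|g| .
\end{equation}
The errors from a cut-off at infinity tend to zero for the following reasons. First, $\zeta\in L^4$. Second, $(\partial_1-\nu\Delta)H=\sigma-v\cdot\nabla H\in L^1$ by Theorem \ref{thm:known}(b), and the fundamental solution of $\partial_1-\nu\Delta$ has the cross-sectional integrals $\min\{1,e^{x_1/\nu}\}$. So $\int|H|\dd x'$ is bounded and tends to $0$ as $x_1\to-\infty$.

By H\"older's inequality and local div--curl estimates,
\[
[\zeta^4]\le C\int g^4\le C\eps^4R^{-4}\int_{\supp M_\mu}(1+|\nabla v|^4)\le C\eps^4\big(R^{-3}+[\zeta^4]\big).
\]
For small $\eps$ we conclude that
\begin{equation}\label{cross2}
[H]\le C\eps R,\qquad[\zeta^4]\le C\eps^4R^{-3}.
\end{equation}

\emph{Step 2: a weighted estimate.} For a point $x_0$ at distance $r_0$ from the axis, define $\varrho>0$ by $\varrho(\varrho+r_0)=R$, and let $w_{x_0}=\varrho^{-3}(1+|x-x_0|/\varrho)^{-5/2}$. These are $A_1$ weights with a common constant. The mean of an axisymmetric function $\Theta\ge0$ over $\ball_\rho(x_0)$ is at most $C[\Theta]/(\rho(\rho+r_0))$. Summation over $\rho=2^j\varrho$ gives
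\begin{equation}\label{weight}
\int\Theta\,w_{x_0}\le C[\Theta]/R .
\end{equation}
In particular $A\coloneqq\sup_{x_0}\int|v|^2w_{x_0}$ is finite by \eqref{decay}.

Write the momentum equation as $\curl v\times u+\nabla H+\nu\curl\curl v=f$, and take the vector product with $e_1$. Since $e_1\cdot\curl v=0$, we get
\[
(1-\nu\partial_1)\curl v=e_1\times\Div\Sigma,\qquad\Sigma=F\otimes e_1-\big(H-\tfrac12|v|^2\big)I-v\otimes v,
\]
where $F=\int_{-\infty}^{x_1}f$ satisfies $[F]\le C\eps R$. The operator $(1-\nu\partial_1)^{-1}$ is an average of translations in $x_1$. So \eqref{cross2} and \eqref{weight} show that the bounded field $\Sigma^\nu=(1-\nu\partial_1)^{-1}\Sigma$ satisfies $\int|\Sigma^\nu|w_{x_0}\le C(\eps+A)$.

The field $v$ is obtained from $\Sigma^\nu$ by second-order Riesz transforms. Indeed, the difference is harmonic and lies in $L^2(w_{x_0})$, hence vanishes. These transforms are of weak type $(1,1)$ for $A_1$ weights \cite[Chapter 7]{Duo}. Therefore
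\[
\int|v|^2w_{x_0}\le2\norm v_\infty\norm v_{L^{1,\infty}(w_{x_0})}\le C\norm v_\infty(\eps+A).
\]
For small $\delta$ this gives
\begin{equation}\label{A}
A\le C\eps\norm v_\infty .
\end{equation}

\emph{Step 3.} By \eqref{cross2}, the mean of $\varpi^4$ over $\ball_\varrho(x_0)$ is at most $C(\varrho+r_0)^4\eps^4R^{-4}=C(\eps/\varrho)^4$. The interior div--curl estimate yields $|v(x_0)|\le C\sqrt A+C\eps$, and \eqref{A} completes the proof.
\end{proof}

We next let $R\to\infty$ with $\eps$ fixed. Take solutions as in Lemma \ref{lem:apriori} with $\theta=1$, and regard $(v_1,v_r)$ as a plane field $(v_1,v_2)$ of the variable $y$. By \eqref{cross2} it is bounded in $W^{1,4}_{\rm loc}$. Along a subsequence, $\mu$ converges, $v$ converges locally uniformly, and $H$ converges to a measure with bounded mass on vertical strips of unit width. The limit satisfies
\begin{equation}\label{Euler}
\Div v=0,\qquad\varpi\,(-u_2,u_1)+\nabla H=f=-M_\mu u\qquad\text{in }\R^2,
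\end{equation}
where $\varpi=\partial_1v_2-\partial_2v_1$. Hence $v,H\in W^{1,4}_{\rm loc}$. The factor $\eta$ in \eqref{cross} shows that $\varpi=0$ for $y_1<-\ell-1$. There $H$ is constant, and thus $H=0$. By \eqref{A}, the means of $|v|^2$ over large discs about $0$ tend to zero. We call such a limit a \emph{plane limit}.

The position of the vane relative to the wake of the screen is measured by
\[
\chi=\int_0^\mu u_1(0,y_2)\dd y_2-\int_{-\ell}^0u_2(y_1,0)\dd y_1 ,
\]
and we use the same formula for finite $R$. Let $a_0(\tau)=\int a(y_1,\tau)\dd y_1$ and $\beta(\chi)=\int a_0(\tau)a_0(\tau+\chi)\dd\tau$.

\begin{lem}\label{lem:plane}
There is a number $c_\eps$, depending only on $\eps$, such that every plane limit with $|\chi|\le3$ satisfies
\[
\Big|\mu-c_\eps+\frac\gamma{2\pi\eps}\beta(\chi)\Big|\le C .
\]
\end{lem}

\begin{proof}
Let $\psi$ be the stream function, $\mathrm d\psi=u_1\dd y_2-u_2\dd y_1$. Then $\chi=\psi(P_2)-\psi(P_1)$, and the streamlines are graphs of slope $O(\eps)$. In the coordinates $(y_1,\psi)$ we have $\partial_{y_1}H=f\cdot u/u_1$. So $H=O(\eps)$, and $H$ is supported in a strip of bounded width around one streamline. This strip contains the unit discs about $P_1$ and $P_2$. Integrating along streamlines, we obtain for $|y|<1$
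\begin{equation}\label{H2}
H(P_2+y)=-\eps a_0(y_2+\chi)-\eps\int_{-\infty}^{y_1}a(\tau,y_2)\dd\tau+O(\eps^2).
\end{equation}

We identify $\R^2$ with $\CC$ and put $w=v_1-iv_2$ and $W=w+\frac12w^2-H$. Then \eqref{Euler} gives
\[
\bar\partial W=\tfrac12(f_1-if_2)-\partial_1H=q+\Div(vH),\qquad q\coloneqq\tfrac12(f_1-if_2)-f\cdot u .
\]
Let $\mathsf C$ and $\mathsf B$ be the Cauchy and Beurling transforms, with kernels $1/(\pi Z)$ and $-1/(\pi Z^2)$. On a unit disc at distance $\rho$ from the strip, the $L^2$ norm of $\mathsf B(\bar wH)$ is $O(\eps^2/(1+\rho))$. Liouville's theorem thus gives
\begin{equation}\label{W}
W=\mathsf Cq+\mathsf B(\bar wH)+wH,\qquad\text{hence}\qquad w=H+\mathsf Cq+O(\eps^2)
\end{equation}
in $L^2$ on every unit disc.

On the unit disc about $P_j$ we have $\mathsf Cq=\eps W_j(\cdot-P_j)+O(\eps^2)$, where $W_j$ depends only on $a$ and $\gamma$. Let $\Lambda_j$ be the integral of $f_2$ over this disc. There $f_2=-\eps a(y-P_1)v_2$ for $j=1$, and $f_2=-\eps a(y-P_2)(v_2+\gamma+\gamma v_1)$ for $j=2$. From \eqref{H2} and \eqref{W} we infer
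\begin{equation}\label{lift}
\Lambda_2-\Lambda_1=c_\eps'+\gamma\eps^2\beta(\chi)+O(\eps^3),
\end{equation}
where $c_\eps'$ depends only on $\eps$.

Let $Z_j=P_j+iC$, with a fixed $C$ such that these points have distance at least $1$ from the strip. We join $Z_1$ to $Z_2$ by two vertical segments and a horizontal one at height $3\ell$. On this path $H=0$ and $|w|\le2|W|\le C\eps/\min_j|Z-P_j|$. Therefore
\[
\chi-\mu=\im\int w\dd Z+O(1)=\im\int\big(\mathsf Cq+\mathsf B(\bar wH)\big)\dd Z+O(1).
\]
The first term contributes $\frac1{2\pi}(\Lambda_2-\Lambda_1)\log\ell+O(1)$. The second one contributes
\[
\frac1\pi\im\int_{\R^2}(v_1+iv_2)H\Big(\frac1{Z_2-y}-\frac1{Z_1-y}\Big)\dd y .
\]
The region $|y|>4\ell$ gives $O(1)$. In the remaining part of the strip we use $H,v_1=O(\eps)$ and
\[
\Big|\im\frac1{Z_j-y}\Big|\le\frac{C\eps}{|Z_j-y|}+\frac C{|Z_j-y|^2},\qquad
|v_2|\le\sum_{k=1}^2\frac{C\eps}{|Z_k-y|}+O(\eps^2).
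\]
The first bound holds because the strip has slope $O(\eps)$, and the second one holds in the sense of \eqref{W}. So the contribution is $O(1+\eps^3\log\ell)$. Since $\log\ell=\eps^{-3}$, the claim follows from \eqref{lift}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:deg}]
We first note a compactness property, for fixed $\nu$; compare \cite{Galdi07}. Let $M_n\ge0$ converge uniformly with $|M_n|\le Ce^{-c|x|}$, and let $v_n\in X_0$ solve \eqref{Brink}. The energy equality bounds $\norm{\nabla v_n}_2$, and the equation gives $\norm{\partial_1v_n}_{V'}\le C(1+\norm{v_n}_4^2)$. By Lemma \ref{lem:R}, $v_n$ is bounded in $X_0$. A weak limit is a solution and so satisfies the energy equality. Hence a subsequence converges in $V$, then in $L^4$ by Lemma \ref{lem:R}, and then in $X_0$ by the equation.

Suppose now that no steady state is degenerate. For a medium $M$, the solutions for $\theta M$ then form a finite covering of $\{0\le\theta\le1\}$, which has one sheet over $\theta=0$. So every medium has exactly one steady state, and it depends continuously on the medium.

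Fix $\eps$ so small that $C_0\eps<\delta$, fix $R$, and consider the media $\theta(M_\mu+\kappa e^{-|x|^2}I)$ with $\kappa>0$. By uniqueness their steady states are symmetric. By compactness and Lemma \ref{lem:apriori}, none of them has $\norm v_\infty=\delta$ if $\kappa$ is small. Continuity in $\theta$ gives $\norm v_\infty<\delta$. For $\theta=1$, the number $\chi$ is a continuous function of $\mu\in[-\ell,\ell]$ with $|\chi-\mu|\le\ell/2$. So there are $\mu_-<\mu_0<\mu_+$ at which $\chi$ takes the values $-3,0,3$.

We let $\kappa\to0$ and then $R\to\infty$. This yields three plane limits with $\chi=-3,0,3$ and $\mu_-\le\mu_0\le\mu_+$. Since $\beta(\pm3)=0<\beta(0)$, Lemma \ref{lem:plane} gives $|\mu_\pm-c_\eps|\le C$ and $|\mu_0-c_\eps|\ge c/\eps-C$. For small $\eps$ this is a contradiction.
\end{proof}

\section{Purely imaginary eigenvalues}\label{sec:imag}

We first adjust the degenerate state so that Lemma \ref{lem:far} applies.

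\begin{lem}\label{lem:simple}
There is a steady state with $\dim\ker L=1$ and $b_1b_1^*\ne0$.
\end{lem}

\begin{proof}
Take a degenerate steady state, and let $m=\dim\ker L$. Applying Lemma \ref{lem:UC} repeatedly, we find points $x_j$ and vectors $n_j\perp u(x_j)$, $1\le j\le m$, such that the numbers $n_j\cdot\psi(x_j)$ are coordinates both on $\ker L$ and on $\ker L^T$. We use the corresponding bases. The range of the linear term in \eqref{Eexp} on $\cN$ is closed. Concentrating $N$ at $x_j$, we see that it contains $e_j\otimes e_j$. So there are $N_j\in\cN$ with
\[
E\big(L+\textstyle\sum t_jN_j\big)=\operatorname{diag}(t)+O(|t|^2).
\]
Fix $t_2=\dots=t_m=\tau$ small, and let $t_1$ run through $[-\tau,\tau]$. The determinant changes sign, and at a zero the rank is $m-1$. We may thus assume $m=1$.

Suppose that $b_1=0$. By \eqref{b} there is $\psi\in V$ with $L^T\psi=-Me_1$, so that $\Psi^*=\psi+e_1$ solves $L^T\Psi^*=0$. On the hypersurface $\{N\in\cN\mid E(L+N)=0\}$ the kernel is spanned by $\phi_N=\phi+O(N)$. Testing $(L+N)\phi_N=0$ with $\psi$ gives
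\[
b_1(N)=-\dual{N\phi_N}{\Psi^*}=-\dual{N\phi}{\Psi^*}+O(\norm N^2).
\]
By Lemma \ref{lem:UC}, the functionals $N\mapsto\dual{N\phi}{\phi^*}$ and $N\mapsto\dual{N\phi}{\Psi^*}$ are linearly independent. Hence $b_1(N)\ne0$ for some arbitrarily small $N$ on the hypersurface. If $b_1^*=0$, we solve $L\psi=-\partial_1v-Me_1$, obtain $b_1^*(N)=-\dual{N(\psi+e_1)}{\phi_N^*}$, and argue in the same way.
\end{proof}

The next two lemmas show that non-zero imaginary eigenvalues behave generically under perturbations from $\cN$. In particular, they cannot be trapped on the axis.

\begin{lem}\label{lem:kink}
Let $\omega\ne0$ and $\dim\ker(i\omega+L)=1$, and write $E(N)=E(i\omega+L+N)$. If $E'(0)$ is real valued on $\cN$, then the bilinear form $\im E''(0)$ has infinite rank on $\cN$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:UC} there are a ball $U$ and a smooth unit field $n\perp u\neq0$ on $U$ such that $\varphi=n\cdot\phi$ and $\varphi^*=n\cdot\phi^*$ have no zeros. By assumption $\varphi\varphi^*$ is real, so $\varphi=\alpha e^{i\theta}$ and $\varphi^*=\alpha^*e^{-i\theta}$ with smooth real functions. Consider \eqref{Eexp} for $N=a\,n\otimes n$. If the rank were finite, then letting $a\to\delta_y$ would show that the imaginary parts of
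\[
k_y(x)=\varphi^*(x)\varphi(y)\,n(x)\cdot w_y(x)+\varphi(x)\varphi^*(y)\,n(x)\cdot w_y^*(x),\qquad y\in U,
\]
span a finite-dimensional space. Here $w_y=\cG(n(y)\delta_y)$ and $w_y^*=\cG^T(n(y)\delta_y)$, and Lemma \ref{lem:point} applies to both.

Restrict $k_y$ to a line $x=y+\tau m$ with $|m|=1$ and $m\perp\nabla\theta(y)$. There $\theta(x)-\theta(y)=O(\tau^2)$. The real parts of $w_y$ and $w_y^*$ have the same singularity up to bounded terms, and they enter $\im k_y$ with opposite signs. So they contribute $O(\tau^2)$, and we are left with
\[
\im k_y=\frac{\omega\,\alpha(y)\alpha^*(y)}{16\pi}\big(3-(n(y)\cdot m)^2\big)|\tau|+c_0+c_1\tau+o(\tau).
\]
Thus $\im k_y$ is smooth away from $y$ but not at $y$. These functions are linearly independent, a contradiction.
\end{proof}

\begin{lem}\label{lem:generic}
Let $Q$ be a compact interval or rectangle. Let $q\mapsto(\omega_q,N_q)$ be a smooth map from $Q$ to the product of $(0,\infty)$ and a finite-dimensional subspace of $\cN$, such that all $M+N_q$ are media. Then there is an arbitrarily small $N\in\cN$ with the following property. Whenever $A_q=i\omega_q+L+N_q+N$ is not invertible, its kernel is one-dimensional and the real derivative of $q\mapsto E(A_q)$ is onto $\CC$. In particular, all $A_q$ are invertible if $Q$ is an interval.
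\end{lem}

\begin{proof}
We use the following consequence of Sard's theorem, valid since $\dim Q\le2$. Suppose that a closed set of pairs $(\omega,N)$ lies, near each of its points on the image of $Q$, in the zero set of three real functions with independent $N$-derivatives. Then an arbitrarily small translation in $N$ moves the image off this set.

Let $m$ be the largest kernel dimension on the image, and suppose $m\ge2$. The set where this dimension occurs is locally $\{E=0\}$. The range of $E'$ on $\cN$ has real dimension at least three. Otherwise it would be spanned by two complex $m\times m$ matrices $A_1,A_2$. There is $d\ne0$ such that $A_1d$ and $A_2d$ are linearly dependent, and then $d^*\ne0$ with $d^*\cdot A_1d=d^*\cdot A_2d=0$. This contradicts Lemma \ref{lem:UC}. So we can lower $m$ step by step until $m\le1$.

Next consider a zero of the scalar function $E$ at which $E'\colon\cN\to\CC$ is not onto. By Lemma \ref{lem:UC} we can normalize $\phi^*$ so that $E'$ is real there and $E'N_1=1$ for some $N_1$. For any $N_2,N_3\in\ker E'$, all nearby zeros of the same kind satisfy
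\[
\re E=0,\qquad\im\big(E'N_j\,\overline{E'N_1}\big)=0\quad(j=2,3).
\]
At the given zero these three functions have the $N$-derivatives $E'$ and $\im E''(N_j,\cdot)$. By Lemma \ref{lem:kink} they are independent for suitable $N_2,N_3$. After a further translation, $E'$ is therefore onto at all zeros on the image. A last application of Sard's theorem gives the claim.
\end{proof}

\begin{prop}\label{prop:imag}
There are a steady state and $\omega_0>0$ with the following properties. The operators $ik\omega_0+L$ are invertible for $k=0,2,3,\dots$. The kernels of $i\omega_0+L$ and $i\omega_0+L^T$ are spanned by $\phi$ and $\phi^*$ with $\dual\phi{\phi^*}=1$, and $\re\dual{N_0\phi}{\phi^*}\ne0$ for some $N_0\in\cN$.
\end{prop}

\begin{proof}
In this proof $(M,v)$, $L$, $\phi$, $\phi^*$ refer to the state from Lemma \ref{lem:simple}. Choose $N\in\cN$, a symmetric matrix field $P\in C_0^\infty$ and $h^*\in C_0^\infty$ with
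\[
\dual{N\phi}{\phi^*}=\dual{Pu}{\phi^*}=\dual{h^*}\phi=1 .
\]
An upper index $1$ denotes an object itself, and an upper index $2$ its translate by $z$. Translations tend weakly to zero as $|z|\to\infty$. Hence compact operators $T,\tilde T$ on $L^4$ satisfy
\begin{equation}\label{factor}
I+T^1+\tilde T^2=(I+T^1)(I+\tilde T^2)+o(1)
\end{equation}
in norm, uniformly for $T,\tilde T$ in compact sets.

\emph{Step 1: the position.} Let $\Phi=|v|+|\phi|+|\phi^*|+|M|^{1/2}$ and $\Psi=|\nabla\phi^*|$. By Lemma \ref{lem:far} and Young's inequality, the function
\[
\mathfrak e(z)=\norm{\Phi\,\Phi(\cdot-z)}_2+\norm{\Psi\,\Phi(\cdot-z)}_{4/3}+\norm{\Phi\,\Psi(\cdot-z)}_{4/3}
\]
lies in $L^{9/4}(\R^3)$. So $\{\mathfrak e>d^{-5/4}\}$ has measure $o(d^3)$. For each large $d$ we can thus fix $z$ with $|z|\ge cd$ such that $\mathfrak e(z)\le d^{-5/4}$ and \eqref{J} holds.

\emph{Step 2: the steady state.} We look for it in the form
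\[
\hat v=v^1+v^2+\tilde v,\qquad\hat M=\sum_{j=1}^2\big(M^j+\dual{h^{*j}}{\tilde v}P^j\big).
\]
Then \eqref{Brink} is a quadratic equation for $\tilde v\in X_0$. Its residual at $\tilde v=0$ is $\cB(v^1,v^2)+M^1v^2+M^2v^1$, which is $O(d^{-5/4})$ in $V'$. The operator $L+\dual{h^*}\cdot Pu$ is invertible. So by \eqref{factor} the linear part has a uniformly bounded inverse, and there is a solution with $\norm{\tilde v}_{X_0}\le Cd^{-5/4}$. For large $d$, $\hat M$ is a medium. Let $\hat L$ and $\hat\cN$ belong to $(\hat M,\hat v)$.

Let $\Pi(x)$ be the orthogonal projection onto $(e_1+\hat v(x))^\perp$. For $N'\in\cN$ and large $d$, the fields $N'_j=\Pi N'^j\Pi$ lie in $\hat\cN$. The differences $N_j'-N'^j$ are $O(d^{-5/4})$ in $L^2$ and tend to zero uniformly.

\emph{Step 3: a path of invertible operators.} Let $\alpha_j=\dual{\hat L\phi^j}{\phi^{*j}}=O(d^{-5/4})$, and put
\[
L_t=\hat L+(t-\alpha_1)N_1+(t-\alpha_2)N_2 .
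\]
By the choice of $z$,
\begin{equation}\label{res}
\norm{L_t\phi^j}_{V'}+\norm{L_t^T\phi^{*j}}_{X_0'}\le C(|t|+d^{-5/4}).
\end{equation}
Moreover,
\[
\dual{\hat L\phi^1}{\phi^{*2}}=\dual{\cB(v^2,\phi^1)+M^2\phi^1}{\phi^{*2}}+O\big(\norm{\tilde v}_4\,\mathfrak e(z)\big)=-J(z)+O(d^{-5/2}),
\]
and likewise with the indices exchanged and $z$ replaced by $-z$. Thus
\begin{equation}\label{matrix}
\big(\dual{L_t\phi^j}{\phi^{*i}}\big)_{ij}=\begin{pmatrix}t&-J(-z)\\-J(z)&t\end{pmatrix}+O(t^2+d^{-5/2}).
\end{equation}
Because of the opposite signs in \eqref{J}, the singular values of the displayed matrix are at least $c(|t|+d^{-2})$.

Let $L_t\psi=0$, and write $\psi=a_1\phi^1+a_2\phi^2+\psi'$ with $\dual{h^{*j}}{\psi'}=0$. For small $t$, the uniform invertibility from Step 2 and \eqref{res} give $\norm{\psi'}_{X_0}\le C(|t|+d^{-5/4})|a|$. Testing with $\phi^{*i}$ and using \eqref{res} and \eqref{matrix}, we obtain
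\[
c(|t|+d^{-2})|a|\le C(t^2+d^{-5/2})|a| .
\]
So there is $t_0>0$ such that $L_t$ is invertible for $|t|\le t_0$ and all large $d$.

\emph{Step 4: a winding number.} Consider a steady state for which $I+T_\omega$, see \eqref{T}, is invertible for all $\omega\ge0$. Let $\Pi_n$ be real finite-rank operators that converge strongly to $I$ in $L^4$. For large $n$, the argument of $\det(I+\Pi_nT_\omega)$ changes by $\pi\iota$ as $\omega$ runs from $\infty$ to $0$, where $\iota$ is an integer. This integer does not depend on the approximation, is invariant under homotopies, and is additive for products. Its parity is given by the sign of the determinant at $\omega=0$.

We have $E(L+tN)=t+O(t^2)$, and we may assume that $t_0$ is small. So $L\pm t_0N$ are invertible, with determinants of opposite signs. For these operators and small perturbations of them, only $\omega$ in a compact subinterval of $(0,\infty)$ can be singular. By Lemma \ref{lem:generic} there are small $N^\pm\in\cN$ such that $i\omega+L\pm t_0N+N^\pm$ is invertible for all $\omega\ge0$. The associated integers $\iota_\pm$ have different parity.

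We extend the path $L_t$ at its two ends by the segments to $L_{\pm t_0}+N_1^\pm+N_2^\pm$, and parametrize it smoothly. For large $d$ it comes from media, and by \eqref{factor} it still consists of invertible operators. Again by \eqref{factor}, its end points have the integers $2\iota_+\ne2\iota_-$. Hence $i\omega+L_t$ is singular for some $t$ and some $\omega>0$. The same holds for all small translates of the path, with $\omega$ in a fixed compact interval.

Apply Lemma \ref{lem:generic} with $q=(t,\omega)$. Choose $t$ for which a singular $\omega$ exists, and let $\omega_0$ be the largest one. Then no $k\omega_0$, $k=0,2,3,\dots$, is singular. In terms of the new eigenfunctions, the partial derivatives of the reduced function are $i\dual\phi{\phi^*}$ and $\dual{N_0\phi}{\phi^*}$, where $N_0=\partial_tL_t$. They are linearly independent over $\R$, which is the claim.
\end{proof}

We now let $\lambda$ vary. By the implicit function theorem, the steady state of Proposition \ref{prop:imag} and the simple eigenvalue $-i\omega_0$ of $L$ continue smoothly to nearby $(\lambda,M)$. We call this eigenvalue $\sigma(\lambda,M)$.

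\begin{prop}\label{prop:Re}
Arbitrarily close to the data of Proposition \ref{prop:imag} there are $\lambda_0$ and a medium $M_0$ such that $\re\sigma=0$ and $\partial_\lambda\re\sigma\ne0$ at $(\lambda_0,M_0)$.
\end{prop}

\begin{proof}
We vary $M$ by small symmetric fields $A\in C_0^\infty(U)$, where $U$ is a ball that contains $\supp N_0$. Derivatives in the direction $A$ are denoted by dots. We have $L\dot v=-Au$ and $\dot\sigma=\dual{A\phi+\cB(\dot v,\phi)}{\phi^*}$. Therefore $\re\dot\sigma=\int G:A$ with
\[
G=\re(\phi\odot\phi^*)+u\odot\psi^*,\qquad L^T\psi^*=\re\big(\phi\cdot\nabla\phi^*-\phi_j^*\nabla\phi_j\big).
\]
Since $\int G:N_0\ne0$, the set $\{M\mid\re\sigma(\lambda,M)=0\}$ is a hypersurface. Suppose that the proposition is false. Then this hypersurface $\mathcal S$ does not depend on $\lambda$. Let $u,G$ belong to $\lambda=1$, and $\tilde u,\tilde G$ to a nearby value $\tilde\lambda$. Then
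\begin{equation}\label{prop}
\tilde G=c(M)\,G\quad\text{in }U,\qquad c(M)\ne0,\qquad\text{for all }M\in\mathcal S .
\end{equation}

We differentiate identities on $\mathcal S$ in the direction $A=k\otimes k\,\delta_y$, where $k\perp u(y)$ is a unit vector. This means that we approximate $\delta_y$ by test functions and add a multiple of $N_0$ to stay tangent to $\mathcal S$. That multiple contributes only smooth terms. We evaluate on a line $x=y+\tau m$ with a unit vector $m\perp k$, and write $\equiv$ for equality up to functions that have a limit as $\tau\to0$.

We have $\dot u\equiv0$. The fields $\dot\phi$ and $\dot\phi^*$ are the responses to the point forces $-(k\cdot\phi)k\delta_y$ and $-(k\cdot\phi^*)k\delta_y$. Up to gradients and terms in $L^2_{\rm loc}$,
\[
L^T\dot\psi^*=-(k\cdot\psi^*)k\delta_y-(a\cdot\nabla)S(\cdot-y)k,\qquad a=\re\big((k\cdot\phi^*)\phi\big)(y).
\]
The last term adds $-(a\cdot\nabla)S_1(\cdot-y)k$ to $\dot\psi^*$, and $a\cdot k=k\cdot Gk$. So Lemma \ref{lem:point} and \eqref{line} give
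\begin{align}
\dot G&\equiv-k\odot\Big(\frac{Gk}{4\pi|\tau|}+O(1)\Big)-\frac{\sgn\tau}{32\pi}(k\cdot Gk)\,m\odot u,\label{Gdot}\\
\dot{\tilde u}&\equiv-(k\cdot\tilde u)\Big(\frac1{8\pi|\tau|}+O(1)\Big)k+\frac{\sgn\tau}{32\pi}(k\cdot\tilde u)^2m,\label{udot}
\end{align}
with all coefficients taken at $y$. We draw three conclusions at a point $y\in U$ with $0\ne u(y)\ne\tilde u(y)$.

First, let $k$ be orthogonal to both $u(y)$ and $\tilde u(y)$. Then \eqref{Gdot} also holds for $\tilde G,\tilde u$. By \eqref{prop}, the jumps of $m\cdot\dot{\tilde G}m$ and $c\,m\cdot\dot Gm$ at $\tau=0$ agree. Choosing $m$ parallel to $\tilde u(y)-u(y)$, we get $k\cdot Gk=0$. If $\tilde u(y)$ is parallel to $u(y)$, the quadratic form $G(y)$ therefore vanishes on $u(y)^\perp$. Otherwise let $n=u\times\tilde u/|u\times\tilde u|$. Then $n\cdot Gn=0$ near $y$ for all nearby $M\in\mathcal S$.

Second, we differentiate this identity with $k\perp u(y),n(y)$ and $m=n(y)$. Then $k\cdot\tilde u(y)\neq0$, and $\eta=n(x)\cdot k/(8\pi|\tau|)$ is bounded. From $\dot n\cdot n=0$, $\dot n\cdot u=-n\cdot\dot u$, $\dot n\cdot\tilde u=-n\cdot\dot{\tilde u}$ and \eqref{udot} we obtain
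\[
\dot n\equiv\Big(\eta-\frac{\sgn\tau}{32\pi}\,k\cdot\tilde u\Big)k .
\]
By \eqref{Gdot}, $n\cdot\dot Gn\equiv-2\eta\,n\cdot Gk$. Hence
\[
0=n\cdot\dot Gn+2n\cdot G\dot n\equiv-\frac{\sgn\tau}{16\pi}(k\cdot\tilde u)(n\cdot Gk),
\]
so that $n\cdot Gk=0$. By \eqref{prop} we may exchange the roles of $u$ and $\tilde u$. It follows that $Gn=0$ near $y$ for all nearby $M\in\mathcal S$.

Third, we differentiate $Gn=0$ with the same $k$ and $m$, and multiply by the constant vector $u(y)$. The terms with $\eta$ cancel again, and the vanishing of the jump gives
\[
\tfrac12|u|^2\,k\cdot Gk+(k\cdot\tilde u)(u\cdot Gk)=0\qquad\text{at }y .
\]

In both cases, the restriction of the form $G(y)$ to $u(y)^\perp$ has norm at most $2|G||\tilde u-u|/|u|$. The field $\partial_\lambda u\in e_1+V$ solves $L\partial_\lambda u=0$, so it is non-zero on a dense set by Lemma \ref{lem:UC}. At such points $\tilde u\ne u$ for $\tilde\lambda\ne1$ close to $1$, and we let $\tilde\lambda\to1$. Thus $G$ vanishes on $u^\perp$ throughout $U\cap\{u\ne0\}$. This contradicts $\int G:N_0\ne0$.
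\end{proof}

\section{Main results}\label{sec:main}

We return to rigid bodies. Velocity fields $u$ are extended by zero to $K$.

\begin{thm}\label{thm:main}
There are a compact set $K\subset\R^3$ with smooth boundary, diffeomorphic to a closed ball, numbers $\lambda_0,\omega_0>0$, and a smooth branch $u_\lambda\in\lambda e_1+X_0$ of steady solutions to \eqref{NS}, for $\lambda$ near $\lambda_0$, with the following properties.
\begin{enumerate}[(a)]
\item The linearization at $u_{\lambda_0}$ has the simple eigenvalues $\pm i\omega_0$, and they cross the imaginary axis with non-zero speed as $\lambda$ passes $\lambda_0$. No other number $ik\omega_0$, $k\in\Z$, is an eigenvalue.
\item There is a smooth curve $\rho\mapsto(\lambda(\rho),\omega(\rho))$, equal to $(\lambda_0,\omega_0)$ at $\rho=0$, such that for all small $\rho\ne0$ problem \eqref{NS} with $\lambda=\lambda(\rho)$ has a solution $u^\rho\in C^\infty(\TT\times\overline\Omega)$ of minimal period $\mathcal T=2\pi/\omega(\rho)$. With an eigenfunction $\phi$ from (a),
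\[
\sup_t\big\|u^\rho(t)-u_{\lambda(\rho)}-2\rho\re(e^{i\omega(\rho)t}\phi)\big\|_4\le C\rho^2 .
\]
\item The field $v=u^\rho-\lambda(\rho)e_1$ satisfies the pointwise estimates \eqref{decay}.
\end{enumerate}
\end{thm}

\begin{rem}
By scaling, for any viscosity and any non-zero velocity at infinity there is a body with a non-stationary time-periodic flow. The body consists of finitely many ellipsoids joined by thin rods. We do not claim that $\lambda_0$ marks the first loss of stability, and we do not determine the direction of the bifurcation.
\end{rem}

For the proof we treat porous and rigid obstacles together. Fix a ball $\ball_{R_0}$. An \emph{obstacle} $\ob$ is either a bounded symmetric field $M\ge0$ with compact support in $\ball_{R_0}$, or a smoothly bounded compact set $K\subset\ball_{R_0}$ with connected complement. Let $V_K=\{w\in V\mid w|_K=0\}$. It is the closure of $C_{0,\sigma}^\infty(\R^3\setminus K)$; see \cite[Section III.5]{GaldiBook}. For $f\in V'$ we define
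\[
w=\cR_\omega^\ob f=\cR_\omega(f+g),
\]
where the reaction $g\in V'$ is determined by $g=-Mw$ in the first case, and by $w\in V_K$ and $g|_{V_K}=0$ in the second.

\begin{lem}\label{lem:obst}
The operators $\cR_\omega^\ob$ are well defined. Uniformly in $\ob$, they satisfy $\norm{\nabla\cR_\omega^\ob f}_2\le\norm f_{V'}$ and
\[
\norm g_{V'}\le C(1+|\omega|)\norm f_{V'},\qquad\norm{\cR_\omega^\ob f}_4\le C(1+|\omega|)^{-1/8}\norm f_{V'} .
\]
For $\omega$ in a compact subset of $(0,\infty)$, the operators $\cR_{k\omega}^\ob\colon V'\to L^4$ depend smoothly on $(\lambda,\omega)$, and for $k\ne0$ they are bounded from $V'$ to $L^2$. All bounds are uniform in $\ob$ and $k\in\Z$.
\end{lem}

\begin{proof}
A cut-off and Bogovski\u\i's operator give a bounded operator $\cE$ on $V$ such that $\cE\varphi=\varphi$ in $\ball_{R_0}$ and $\supp\cE\varphi\subset\ball_{2R_0}$. Every reaction satisfies $\dual g\varphi=\dual g{\cE\varphi}$. Testing the equation for $w=\cR_\omega(f+g)$ with $\cE\varphi$, we get
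\[
\norm g_{V'}\le C(1+|\omega|)\big(\norm{\nabla w}_2+\norm f_{V'}\big).
\]
For $f=0$ this shows that $\re\dual g{\overline{\cR_\omega g}}$ is coercive on the annihilator of $V_K$. The Lax--Milgram lemma then gives existence and uniqueness for $\ob=K$. In both cases $\dual g{\bar w}\le0$, so that $\norm{\nabla w}_2\le\norm f_{V'}$. For $\ob=M$, existence and uniqueness now follow from the Fredholm alternative. We also obtain the bound for $g$, and with it a uniform bound for $\cR_\omega^\ob\colon V'\to X_\omega\subset L^4$ if $|\omega|\le1$. Smoothness for $k=0$ follows by a Neumann series, since $\partial_1\colon X_0\to V'$ is bounded.

For $|\omega|\ge c$, the sesquilinear form $\mathfrak a$ of the problem, defined on $V\cap L^2$ or $V_K\cap L^2$, satisfies $|\mathfrak a(w,w)|\ge c(\norm{\nabla w}_2^2+|\omega|\norm w_2^2)$. Moreover, it is affine in $(\lambda,\omega)$. This gives the remaining statements by interpolation and another Neumann series.
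\end{proof}

Fix $\mathbf e\in C^\infty_{0,\sigma}(\R^3)$ with $\mathbf e=e_1$ in $\ball_{R_0}$. The linear Oseen flow past $\ob$ is $\lambda e_1+v_\lambda^\ob$, where $v_\lambda^\ob=\lambda\big(\cR_0^\ob(\lambda\partial_1-\Delta)\mathbf e-\mathbf e\big)$. Steady flows $\lambda e_1+v$ past $\ob$ correspond to solutions $v\in L^4$ of
\begin{equation}\label{steady}
v=v_\lambda^\ob-\cR_0^\ob\Div(v\otimes v).
\end{equation}

\begin{defn}\label{def:Hopf}
Let $v$ solve \eqref{steady} for $\lambda=\lambda_0$, and let $I+\cR_0^\ob\cB(v,\cdot)$ be invertible on $L^4$. Let $v_\lambda$ be the resulting smooth branch of solutions, and set $A_{\lambda,\omega}=I+\cR_\omega^\ob\cB(v_\lambda,\cdot)$. We call $(\lambda_0,\omega_0)\in(\frac12,2)\times(0,\infty)$ a \emph{Hopf point} of $\ob$ if
\begin{enumerate}[i.]
\item $A_{\lambda_0,k\omega_0}$ is invertible for all integers $k\ge2$,
\item $\dim\ker A_{\lambda_0,\omega_0}=1$, and $(\lambda,\omega)\mapsto E(A_{\lambda,\omega})\in\CC$ has an invertible real derivative at $(\lambda_0,\omega_0)$.
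\end{enumerate}
\end{defn}

If $L_\lambda$ denotes the linearization at $v_\lambda$, this derivative is a non-zero multiple of $i\dual\phi{\phi^*}\dd\omega+\dual{(\partial_\lambda L_\lambda)\phi}{\phi^*}\dd\lambda$. So condition ii says that the eigenvalue is simple and crosses the imaginary axis with non-zero speed.

We write $\ob_n\to\ob$ if $\cR_{\omega_n}^{\ob_n}\Div F_n\to\cR_\omega^\ob\Div F$ in $L^4$ whenever $(\lambda_n,\omega_n)\to(\lambda,\omega)$ and $F_n\rightharpoonup F$ in $L^4$ with supports in a fixed ball. For any sequence of obstacles, the reactions $g_n=g_n\circ\cE$ can be represented by a bounded sequence in $H^{-1}$ with supports in a fixed ball. By Lemma \ref{lem:R}, along a subsequence,
\begin{equation}\label{limit}
w_n\coloneqq\cR_{\omega_n}^{\ob_n}\Div F_n\to w=\cR_\omega(\Div F+g)
\end{equation}
strongly in $L^4$ and weakly in $V$. To prove $\ob_n\to\ob$ it thus suffices to identify $g$ as the reaction of $\ob$. In particular, constant sequences converge.

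\begin{lem}\label{lem:persist}
If $\ob_n\to\ob$ and $\ob$ has a Hopf point, then so has $\ob_n$ for large $n$.
\end{lem}

\begin{proof}
By density and Lemma \ref{lem:obst}, $\cR_0^{\ob_n}\Div F\to\cR_0^\ob\Div F$ for all $F\in L^2$. For $v\in L^4$, the operators $\cR_\omega^{\ob_n}\cB(v,\cdot)$ converge in norm to $\cR_\omega^\ob\cB(v,\cdot)$, uniformly in $(\lambda,\omega)$. Indeed, Lemma \ref{lem:obst} reduces this to $v\in C_0^\infty$ and bounded $\omega$, where it follows from the definition.

The contraction principle now yields solutions $v_\lambda^n\to v_\lambda$ of \eqref{steady} for $\ob_n$, uniformly for $\lambda$ near $\lambda_0$. The operators $A^n_{\lambda,\omega}$ converge uniformly. So the invertibility conditions hold in a fixed neighborhood of $(\lambda_0,\omega_0)$, and the reduced functions converge uniformly there. They are bounded in $C^2$ by Lemma \ref{lem:obst}, hence converge in $C^1$. Thus the non-degenerate zero persists.
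\end{proof}

The first part of the next lemma is a version of Brinkman's law \cite{Allaire,HMS}. We include a proof for the convergence used here, with test functions as in the method of reflections.

\begin{lem}\label{lem:hom}
\begin{enumerate}[(a)]
\item Let $M=1_{\ball_R}M_0$ with a medium $M_0$ and $R<R_0$. Then $K_n\to M$ for some finite unions $K_n$ of disjoint ellipsoids.
\item If $K\subset\ball_{R_0}$ is a finite union of disjoint ellipsoids, then $K_n\to K$ for some obstacles $K_n$ that are diffeomorphic to a closed ball.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $x_j$ run through $n^{-1}\Z^3\cap\ball_R$, and let $K_n$ be the union of the ellipsoids $K_{n,j}=x_j+n^{-3}D(M(x_j))\overline\ball_1$. Fix $\varphi\in C_{0,\sigma}^\infty(\R^3)$, and put $U=S*(M\varphi)$. Let $U_j\in V$ be the Stokes flow outside $K_{n,j}$ that equals $\varphi(x_j)$ on $K_{n,j}$. It is orthogonal in $V$ to all fields that vanish on $K_{n,j}$, and $\norm{\nabla U_j}_2^2\le Cn^{-3}$. By the choice of $D$,
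\[
\big|\nabla^l\big(U_j-n^{-3}S(\cdot-x_j)(M\varphi)(x_j)\big)\big|\le Cn^{-6}|x-x_j|^{-2-l}\qquad(l=0,1)
\]
for $|x-x_j|\ge Cn^{-3}$.

We compare Riemann sums with integrals. The field $Z_n=U-\sum U_j$ has $\nabla Z_n\to0$ in $L^1_{\rm loc}(\R^3)$ and in $L^2(\ball^{R_0})$. On $\ball_{Cn^{-3}}(x_i)$, the fields
\[
r_i=\varphi-\varphi(x_i)+U-\sum_{j\ne i}U_j
\]
are $o(1)$ and have bounded gradients, uniformly in $i$. Let $\cE_i$ be a copy of $\cE$, scaled to this ball so that it leaves the values on $K_{n,i}$ unchanged. Then $\norm{\nabla\cE_ir_i}_2^2=o(n^{-3})$. By orthogonality,
\[
\int\nabla U_i:\nabla\sum_{j\ne i}U_j=\int\nabla U_i:\nabla\cE_i\sum_{j\ne i}U_j=O(n^{-3}),
\]
so $Z_n$ is bounded in $V$. Put
\[
\varphi_n=\varphi+\cE Z_n-\sum_i\cE_ir_i\in V_{K_n}.
\]
These fields have supports in a fixed ball, and $\varphi_n-\varphi-Z_n\to0$ in $V$. In particular $\varphi_n\to\varphi$ in $L^2$ and $\nabla\varphi_n\to\nabla\varphi$ in $L^{4/3}$. The fields $w_n$ from \eqref{limit} are orthogonal to all $U_j$. Hence
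\[
\int\nabla w_n:\nabla\varphi_n=\int\nabla w_n:\nabla(\varphi+U)+o(1)\to\int\nabla w:\nabla\varphi+\int Mw\cdot\varphi .
\]
Testing the equation for $w_n$ with $\varphi_n$ and passing to the limit, we find $g=-Mw$.

(b) Join the ellipsoids, in the pattern of a tree, by disjoint smooth arcs in $\ball_{R_0}$ that meet $K$ only at their end points, transversally. Let $K_n$ be smooth regular neighborhoods that shrink to the union of $K$ and the arcs. They are diffeomorphic to a closed ball. In \eqref{limit} we have $w\in V_K$, and $g$ annihilates all $\varphi\in C_{0,\sigma}^\infty(\R^3\setminus K)$ that vanish near the arcs. It remains to see that these fields are dense in $V_K$.

Let $\varphi\in C_{0,\sigma}^\infty(\R^3\setminus K)$. In a thin tube around an arc, the homotopy formula for the retraction onto the arc gives $\varphi=\curl a$, since two-forms vanish on a curve. The smooth potential $a$ vanishes on the arc and near its ends. Let $\eta_\delta$ be a logarithmic cut-off, equal to $1$ within distance $\delta^2$ of the arc and to $0$ beyond distance $\delta$. Then $\norm{\nabla^2(\eta_\delta a)}_2^2\le C/|\log\delta|$. Subtracting $\curl(\eta_\delta a)$ from $\varphi$ for every arc gives the required approximation.
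\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $M_0$ from Proposition \ref{prop:Re}, so close to the medium of Proposition \ref{prop:imag} that the invertibility statements remain true. As $R\to\infty$ we have $1_{\ball_R}M_0\to M_0$ in $L^1\cap L^\infty$. By the implicit function theorem, the obstacle $1_{\ball_R}M_0$ therefore has a Hopf point for large $R$. We fix $R_0>R$ and apply Lemma \ref{lem:persist} to both parts of Lemma \ref{lem:hom} in turn. This gives a body $K$, diffeomorphic to a closed ball, with a Hopf point $(\lambda_0,\omega_0)$, and proves (a).

For (b), let $Y$ be the Banach space of series $w(\tau)=\sum_{k\in\Z}w_ke^{ik\tau}$ with $w_{-k}=\bar w_k$ and $\sum\norm{w_k}_4<\infty$. We look for $u=\lambda e_1+v_\lambda+\rho w(\omega t)$. With $h,h^*$ as in \eqref{border} for $A_{\lambda_0,\omega_0}$, consider the system
\begin{equation}\label{Hopf}
A_{\lambda,k\omega}w_k+\rho\,\cR_{k\omega}^K\Div(w\otimes w)_k=\delta_{k1}\,c\,h\quad(k\ge0),\qquad\dual{h^*}{w_1}=1
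\end{equation}
for $(w,c)\in Y\times\CC$. By Lemma \ref{lem:obst} it depends smoothly on all variables, and $A_{\lambda,k\omega}\to I$ as $k\to\infty$. For $\rho=0$ it is linear and invertible, and its solution has $c=E(A_{\lambda,\omega})$. The implicit function theorem gives a smooth solution $(w,c)(\lambda,\omega,\rho)$. By condition ii of Definition \ref{def:Hopf}, a second application gives a smooth curve $(\lambda(\rho),\omega(\rho))$ on which $c=0$.

Along this curve $u$ is a weak solution to \eqref{NS}, and $w=2\re(e^{i\tau}\phi)+O(\rho)$ in $Y$. Since $w_1\ne0$, the minimal period is $2\pi/\omega(\rho)$ for $\rho\ne0$. From \eqref{Hopf} and Lemma \ref{lem:obst} we get
\[
\sum_k\norm{\nabla w_k}_2+\sum_{k\ne0}\norm{w_k}_2<\infty .
\]
So $v=u-\lambda e_1$ lies in $L^2(\TT;V)$, and $\cP_\perp v\in L^\infty(\TT;L^2)\cap L^6(\TT\times\Omega)$. For a smooth exterior domain and smooth data, every weak solution in this class belongs to $C^\infty(\TT\times\overline\Omega)$ together with its pressure; see \cite[Theorem 1.2]{EiterReg}.

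Finally, $v$ has no flux through large spheres. So there is a smooth solenoidal field on $\TT\times\R^3$ that agrees with $v$ outside a ball. It solves the whole-space problem with a force in $C_0^\infty(\TT\times\R^3)$, and Theorem \ref{thm:known}(a) yields (c). In particular, the condition at infinity in \eqref{NS} holds uniformly in time, which completes the proof of (b).
\end{proof}

\end{document}
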